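# Non-existence of strong-type and Mach reflections in self-similar potential flow

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider shock reflection at a ramp and supersonic flow onto a wedge, for self-similar potential flow. Elling ruled out strong-type shocks in flows that have one $C^1$ reflected shock with a continuous subsonic region behind it. We remove all assumptions on the pattern: shocks, expansion fans and supersonic regions may be arranged in any way, subject only to a local regularity and admissibility condition. We prove that whenever regular reflection is locally possible, every such solution has the weak-type one (the critical-type one at the critical angle). In this range there are no strong-type reflections, no Mach reflections and no detached shocks. The pressure may be any increasing convex function of density.

## 1 Introduction

A plane shock that runs along a wall into a ramp is reflected, in a pattern that grows linearly with time. In a *regular reflection* the incident and reflected shocks meet on the ramp. In a *Mach reflection* they meet above it, and a third shock leads down to the wall. A related flow arises when a wedge is suddenly placed in a supersonic stream. There the shock is either attached to the tip or stands ahead of it.

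In both problems a regular or attached shock must turn a known stream through a known angle. Beyond a critical angle this is impossible. Below it there are two candidates, *weak-type* and *strong-type*, and the jump conditions allow both. Conjectures going back to Prandtl and von Neumann (see [2, 5]) say that the weak-type shock is selected, and that it appears whenever it is locally possible. The latter is the *detachment criterion*.

For polytropic potential flow, weak-type solutions of the ramp problem were constructed by Chen and Feldman [4, 5] and Elling [11]. They exist up to the critical angle, unless the reflected shock reaches the foot of the ramp first. Weak-type wedge flows were constructed by Elling and Liu [14], and for all subcritical angles by Bae, Chen and Feldman [2].

Less is known about other solutions with the same data. Elling [12] excluded strong-type solutions with a $C^1$ reflected shock that bounds an elliptic region of continuous velocity. This is the closest earlier result; a version for the wedge is in an appendix of [2]. Chen, Feldman and Xiang [6] obtain uniqueness among weak-type configurations with a convex transonic shock.

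These results prescribe the pattern. They leave open a strong-type shock followed by secondary shocks or supersonic pockets, and they do not address Mach reflections or detached shocks. Such structures are realistic: computations show chains of supersonic patches with centered fans [16]. The difficulty is that the maximum principle fails in supersonic regions.

In this article we show that, up to and including the critical angle, *every* admissible self-similar solution has the weak-type (or critical-type) regular reflection. The precise statement is Theorem 3.

As in [12] and [5], we compare the solution with constant states. The new ingredient is a family of barriers, built from constant states, that are subsonic wherever they can touch the solution. At a contact point the solution inherits the velocity of the barrier, so ellipticity need not be assumed. We move the barriers in the manner of the sliding method [3]. Supersonic contact points are treated by the relative energy method of Dafermos and DiPerna [7, 8]. The wave structure in Section 3.1 is classical; compare [15].

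## 2 Self-similar potential flow

### 2.1 Equations

The pressure $p(\rho)$ is smooth on $(0,\infty)$, with $p'>0$ and $p''\ge0$. This includes $p=\rho^\gamma$ for $\gamma\ge1$. The sound speed $c=\sqrt{p'}$ is nondecreasing, and $\pi$ is defined by $d\pi/d\rho=c^2/\rho$.

Let $\xi=(\xi_1,\xi_2)$ be position divided by time. The pseudo-potential $\chi$ gives the pseudo-velocity $z=\nabla\chi$ and the velocity $v=z+\xi$. The equations are
$$\pi(\rho)=-\chi-\tfrac12|z|^2,\qquad \nabla\cdot(\rho z)+2\rho=0. \tag{1}$$
The flow is *subsonic* if $|z|<c$ and *supersonic* if $|z|>c$. At walls, $z$ is tangential.

A constant *state* $U=(\rho_U,v_U)$ has
$$\chi_U=-\pi_U-\tfrac12|\xi-v_U|^2,\qquad z_U=v_U-\xi .$$
The difference of two such functions is affine. We call $U$ *parallel* to a wall if it satisfies the slip condition there, that is, if $v_U$ lies on the line of the wall.

### 2.2 Shock conditions

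Across a shock with downstream normal $n$, both $\chi$ and $\rho z\cdot n$ are continuous, and $z\cdot n$ decreases. Let $U$ be the upstream state, $\rho>\rho_U$ the downstream density, and $\Delta=\pi(\rho)-\pi_U$. The upstream and downstream normal speeds $h,k$ satisfy $\rho_Uh=\rho k$ and $h^2-k^2=2\Delta$. Hence
$$V_U(\rho):=h-k=\Big(2\Delta\,\frac{\rho-\rho_U}{\rho+\rho_U}\Big)^{1/2},\qquad (\rho_Uh)^2=\frac{\int_{\rho_U}^\rho (rc(r))^2r^{-3}dr}{\int_{\rho_U}^\rho r^{-3}dr}. \tag{2}$$
Since $rc(r)$ increases, $h>c_U$, $k<c(\rho)$, and $h$ increases with $\rho$. Also $|\rho z|$ does not decrease across a shock, and it increases if the shock is oblique.

The fraction in $V_U$ equals $\tanh(\frac12\ln(\rho/\rho_U))$. This is an increasing concave function of $\pi$, because $d\ln\rho/d\pi=c^{-2}$. So $V_U$ is a geometric mean of concave functions, and *$V_U$ is increasing and concave in $\pi$*.

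If $|v_d-v_u|=V_u(\rho_d)$, then $\min(\chi_u,\chi_d)$ is a straight shock. We denote it by $u\to d$.

### 2.3 Shock polar

Fix a point $\xi$. Each $z$ with $|z|\le|z_U|$ determines a state with the same value of $\chi$ at $\xi$ as $U$. Its density $\rho(z)$ is given by (1). The function
$$\Gamma_U(z)=V_U(\rho(z))-|z-z_U|$$
is strictly concave. The *polar* of $U$ is $\{\Gamma_U=0\}$, and its *inside* is $\{\Gamma_U>0\}$. (Convexity of such polars is known [10, 13].)

On the circle $\rho(z)=\rho$, the inside consists of those $z$ whose angle with $z_U$ is less than the deflection angle $\Theta_U(\rho)$ of the shock with that density. Expanding both sides gives
$$(\rho z-\rho_Uz_U)\cdot(z_U-z)=\tfrac12(\rho+\rho_U)\big(V_U(\rho)^2-|z-z_U|^2\big). \tag{3}$$

**Lemma 1.** *Let $z\ne z_U$ and $n=(z_U-z)/|z_U-z|$.*

*(a) If $z$ is inside the polar, then $z\cdot n>0$ and $z_U\cdot n>c_U$. Any shock with upstream state $U$ and upstream normal speed at least $z_U\cdot n$ has downstream density greater than $\rho(z)$.*

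*(b) If $z$ is on the polar and not subsonic, then $\lambda z$ is inside for all $\lambda<1$ down to, and slightly beyond, the sonic value.*

*Proof.* (a) With $V=|z_U-z|$ we have $z_U\cdot n=\Delta/V+V/2$ and $z\cdot n=\Delta/V-V/2$. Both decrease in $V$ while $V^2<2\Delta$. Since $V<V_U(\rho(z))$, they exceed the values $h$ and $k$ for the density $\rho(z)$. The claims follow from Section 2.2.

(b) Let $\theta\neq0$ be the angle between $z$ and $z_U$. The left side of (3) equals
$$\big(\rho|z|-\rho_U|z_U|\cos\theta\big)\big(|z_U|\cos\theta-|z|\big)-\rho_U|z_U|^2\sin^2\theta .$$
On the polar the second factor is positive, hence so is the first. Both grow as $|z|$ decreases through supersonic values. At the sonic value the first is stationary and the second still grows. ∎

### 2.4 The two problems

By a rotation and a change of observer we may put the ramp, or the wedge side, on the $\xi_1$-axis and give the incoming state $I$ the velocity $v_I=(0,-b)$, $b>0$. Let $o=(0,0)$, and let $O=(-\ell,0)$, $\ell>0$, be the corner. The fluid fills the convex sector $\Omega$ between the walls
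$$A=O+\mathbb R_+(1,0),\qquad B=O+\mathbb R_+(O-v_I).$$
The state $I$ is parallel to $B$ and impinges on $A$.

**Ramp problem.** There is a state $0$ with $v_0=O$ and an incident shock $0\to I$. Outside a bounded set, $\chi=\min(\chi_0,\chi_I)$. Let $P$ be the point where the line $\chi_0=\chi_I$ meets $A$. From $k>0$ we get $P_1>0$. In $\overline\Omega$, the set $\{\chi_0\le\chi_I\}$ lies in $\{\xi_1\ge P_1\}$.

**Wedge problem.** Let $H$ be the state with $v_H=o$ and $V_I(\rho_H)=b$. Outside a bounded set, $\chi=\chi_I$ for $\xi_1<0$ and $\chi=\min(\chi_I,\chi_H)$ for $\xi_1>0$. Let $P=O$. For this problem, all terms involving state $0$ are omitted below.

At a point $(\pm s,0)$ with $s>0$, consider the polar of $I$ and the ray of pseudo-velocities pointing along $A$ towards $o$. The point is *subcritical* if this ray meets the inside of the polar. By concavity the ray then meets the polar twice. The faster state $W$ is *weak-type* and the slower state $S$ is *strong-type*. The point is *critical* if the ray meets the polar but not its inside. Then there is a single, *critical-type* state, which we call both $W$ and $S$.

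**Lemma 2.** *(a) $S$ is subsonic.*

*(b) $\rho_W$ at any subcritical point is less than $\rho_S$ at any subcritical or critical point.*

*(c) For $\rho\ge\rho_S$, with $V=V_I(\rho)>b$ and $\alpha=\sqrt{V^2-b^2}$,*
$$V^2+2c(\rho)\alpha>2(\pi(\rho)-\pi_I). \tag{4}$$

*Proof.* Part (a) follows from Lemma 1(b).

A state with density $\rho$ and velocity $(\alpha',0)$ takes the value $\chi_I$ at $(s,0)$ if and only if $2\alpha's=\alpha'^2+2\Delta-b^2$. This makes $s$ a decreasing function of $\alpha'\in(0,\alpha]$. Let $s(\rho)$ be its value at $\alpha$. The densities on the ray that are inside the polar are then those with $s(\rho)<s$. So the intervals $(\rho_W,\rho_S)$ are nested, and each nonempty one contains the density at a critical point. This gives (b).

For $\rho\ge\rho_S$ the state with $\alpha'=\alpha$ is on the polar at $(s(\rho),0)$. By (b) it is the state $S$ there. Its speed $s(\rho)-\alpha=(2\Delta-V^2)/(2\alpha)$ is therefore less than $c(\rho)$. ∎

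### 2.5 Admissible solutions

A locally Lipschitz function $\chi$ on $\overline\Omega$ is *admissible* if the following three conditions hold.

- **(A1)** The density given by (1) is locally bounded away from $0$, and $\int_\Omega\rho(z\cdot\nabla\zeta-2\zeta)=0$ for all compactly supported Lipschitz $\zeta$ on $\overline\Omega$.
- **(A2)** Each $\xi_0\in\overline\Omega$ has a *profile*: a function $Z(\phi)$ of the polar angle around $\xi_0$, with one-sided limits everywhere. If $\xi_j\to\xi_0$ outside a fixed null set, with angles tending to $\phi$, then each limit point of $z(\xi_j)$ is $Z(\phi-)$ or $Z(\phi+)$. Jumps are compressive: $(Z(\phi+)-Z(\phi-))\cdot e_\phi\le0$.
- **(A3)** If all states of the profile at $\xi_0$ are supersonic, then $z$ has bounded variation near $\xi_0$, up to the walls.

This class contains the piecewise smooth flows with compressive shocks and centered fans, in any arrangement. Shocks need not be smooth or finite in number, and nothing is assumed about where the flow is subsonic. The class contains the ramp and wedge flows considered in [12], and the piecewise $C^1$ solutions constructed in [2, 4, 5, 11, 14].

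**Theorem 3.** *Let $P$ be subcritical or critical, let $W$ be the weak-type (or critical-type) state at $P$, and put $\chi_*=\min(\chi_0,\chi_I,\chi_W)$. Every admissible solution $\chi$ of the ramp or wedge problem has the following properties.*

1. *$\chi=\chi_*$ upstream of $P$, that is, for $\xi_1\ge P_1$ (ramp) or $\xi_1\le P_1$ (wedge). This region contains the whole incident shock, respectively the whole wall $B$.*
2. *$\chi$ and $\chi_*$ have the same profile at $P$.*
3. *If $W$ is supersonic at $P$, then $\chi=\chi_*$ near $P$.*

## 3 Considerations near a single point

In this section $\chi$ is admissible, $\xi_0\in\overline\Omega$, and $x=\xi-\xi_0$.

### 3.1 Profiles

The functions $(\chi(\xi_0+rx)-\chi(\xi_0))/r$ converge to some $|x|G(\phi)$ as $r\downarrow0$, and $Z=Ge_r+G'e_\phi$. Passing to the limit in (A1) gives
$$(\rho G')'=-\rho G,\qquad G'=0\text{ on walls}. \tag{5}$$
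So the jumps of $Z$ are shocks as in Section 2.2.

Suppose a one-sided limit of $|G'|$ differs from $c$. Then $G'\mapsto\rho G'$ is locally invertible, so (5) is a regular ODE on that side, and $Z$ is locally constant there.

Call an angle *radial* if $G'=0$. Near such an angle $Z$ is constant. Unless $Z\equiv0$, radial angles are isolated and alternate between *inflow* angles (minima of $G$, with $G<0$) and *outflow* angles (maxima, with $G>0$).

A subsonic state cannot be upstream of a shock, so it persists in the flow direction up to the next outflow angle. In particular:
$$\text{a profile with a subsonic inflow angle is constant.} \tag{6}$$

**Outgoing waves.** Suppose $G>0$ and $G'>0$ from some angle up to an outflow angle, and the initial state $U$ has $G'>c$. Along a constant state, $G''=-G<0$. So a state with $G'<c$ persists forwards to the outflow angle, and a state with $G'>c$ persists backwards to the start.

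Hence the profile consists of $U$, at most one wave, and a final constant state $f$. The wave is a shock, or a *fan*, meaning an interval on which $G'=c$. In a fan, $Z'=(G+G'')e_\phi$ and $\pi'=-c(G+G'')$, which gives
$$(G+G'')(1+c\,dc/d\pi)=G>0 .$$

Measure the *turning* from $U$ to $f$ against the angular direction of the flow. Then a shock raises the density and has turning $\Theta_U(\rho_f)>0$. A fan lowers the density and has negative turning. The case $G'<0$ is the mirror image.

### 3.2 Contact in the interior of the barrier

**Lemma 4.** *Let $a$ be a state with $v_a\in\overline\Omega$ that is subsonic at $\xi_0$. If $\chi\ge\chi_a$ near $\xi_0$, with equality at $\xi_0$, then $\chi=\chi_a$ near $\xi_0$.*

*Proof.* We have $G\ge z_a\cdot e_r\ge-|z_a|$. Unless $Z\equiv0$, the minimum of $G$ is at an inflow angle, which is therefore subsonic. By (6), $Z$ is constant.

So $(Z-z_a)\cdot x\ge0$ for all directions $x$ into $\Omega$. In the interior this gives $Z=z_a$. On a wall it does too, since $Z$ is tangential and $z_a$ points into $\overline\Omega$. At $O$ we have $Z=0$, and the choice $x=z_a$ gives $z_a=0$.

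Thus $z\to z_a$ at $\xi_0$, and $a$ is parallel to any wall through $\xi_0$. Subtract (A1) for $\chi$ and for $\chi_a$. Near $\xi_0$, the function $\chi-\chi_a\ge0$ then solves a linear, uniformly elliptic equation in divergence form, with bounded coefficients and the natural boundary condition. A bi-Lipschitz change of variables and an even reflection remove the boundary. By Harnack's inequality [9, Theorem 8.20], a nonnegative solution that vanishes at a point vanishes nearby. ∎

### 3.3 Contact at the edge of the barrier

Let $\bar\chi$ be a minimum of one or two states, which have the same value at $\xi_0$. We consider three cases.

- (α) $\xi_0\in\Omega$, and $\bar\chi$ is a single state $u$ or a shock $u\to d$.
- (β) $\xi_0\in\partial\Omega\setminus\{O\}$, and $\bar\chi$ is a state $u$ parallel to the wall.
- (γ) $\xi_0=O$, and $\bar\chi=\chi_I$ or $\min(\chi_I,\chi_W)$; or $\xi_0=P$ in the ramp problem, and $\bar\chi=\min(\chi_0,\chi_I)$.

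In this subsection $W$ and $S$ denote the states at $\xi_0$.

**Proposition 5.** *Let $a$ be a state with $v_a\in\overline\Omega$ and $\chi_a(\xi_0)=\bar\chi(\xi_0)$. Assume that at $\xi_0$ it is subsonic and inside the polar of each state of $\bar\chi$. Assume that near $\xi_0$*
$$\chi=\bar\chi\ \text{ where }\bar\chi<\chi_a,\qquad \chi\ge\chi_a\ \text{ elsewhere}. \tag{7}$$
*In cases (α) and (β), $\chi=\bar\chi$ near $\xi_0$. In case (γ), $\xi_0$ is subcritical and $\chi$ has the profile of $\min(\bar\chi,\chi_W)$. If $W$ is supersonic, these two functions agree near $\xi_0$.*

*Proof.* We first identify the profile, and then prove equality near $\xi_0$.

**Geometry.** For each state $U$ of $\bar\chi$, put $n_U=(z_U-z_a)/|z_U-z_a|$. Then $\chi_U-\chi_a$ is a positive multiple of $n_U\cdot x$. Let $\Sigma$ be the sector of directions into $\overline\Omega$ on which all $n_U\cdot x\ge0$.

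Outside $\Sigma$ the profile is that of $\bar\chi$. In $\Sigma$ we have $G\ge z_a\cdot e_r$. By Lemma 1(a), $\Sigma$ contains the direction of $z_a$, and the flow enters $\Sigma$ with normal speed $z_U\cdot n_U>c_U$ through each boundary ray that is not a wall.

If $\bar\chi$ contains a shock $u\to d$ with normal $n_0$, write $z_d=kn_0+z^tt_0$, where $t_0$ is a unit tangent and $z^t\ge0$. Then
$$k<c_d<z_d\cdot n_d\le k+z^t\,t_0\cdot n_d,\qquad\text{so}\quad t_0\cdot n_d>0. \tag{8}$$

In case (α), $t_0$ is therefore interior to $\Sigma$ and $-t_0$ is outside it. So $\Sigma$ has two entry rays, with states $u$ and $d$. We put $d=u$ if there is no shock.

In case (β), $\Sigma$ lies between an entry ray and a wall.

In case (γ), let $\tau$ be the unit vector from $\xi_0$ towards $o$, and $\nu=(0,1)$. Write $z_I=s\tau-b\nu$ and $z_a=q_1\tau+q_2\nu$, where $q_2\ge0$. From $z_a\cdot n_I>0$ we get $0<q_1<s$. Hence
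$$\chi_I<\chi_a\quad\text{on the quadrant }\{x\cdot\tau\le0,\ x\cdot\nu\ge0\}\setminus\{0\}. \tag{9}$$
So $\Sigma$ lies between the wall ray $\tau$ and an entry ray. The entry state is $I$. Indeed, state $0$, if present, lies in the quadrant (9). State $W$, if present in $\bar\chi$, lies in $\Sigma$ by (8).

**No incoming waves.** An inflow angle in $\Sigma$ would have $|Z|=-G\le|z_a|$. It would be subsonic, contradicting (6). So $\Sigma$ contains exactly one radial angle, an outflow angle, which is the wall in cases (β) and (γ). Its state $f$ has $|z_f|=\max_\Sigma G\ge|z_a|$, so
$$\rho_f\le\rho_a. \tag{10}$$

Follow an entry state $U$ into $\Sigma$. While $G\le0$, its normal speed $|G'|$ increases. So it could only change by a shock with upstream normal speed at least $z_U\cdot n_U$. By Lemma 1(a) the new state would be denser than $a$, hence subsonic, hence equal to $f$. This contradicts (10).

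Thus each entry state is joined to $f$ by at most one outgoing wave.

**The profile.** In case (β) the turning is zero, so there is no wave.

In case (γ) the turning is positive, so the wave is a shock and $f$ is $W$ or $S$. Since $q_2\ge0$, the angle between $z_a$ and $z_I$ is at least that between $\tau$ and $z_I$. So $|z_a|\tau$ is inside the polar of $I$. Hence $\xi_0$ is subcritical and $\rho_a<\rho_S$. By (10), $f=W$.

In case (α), let $\theta_u,\theta_d$ be the turnings on the two sides. Their sum depends only on the entry states, so it is the same as for $\bar\chi$:
$$\theta_u+\theta_d=\Theta_u(\rho_d),$$
where $\Theta_u(\rho_u)=0$.

Suppose $\rho_f>\rho_d$. Then both waves are shocks. By (10) the segment $[z_d,z_a]$ has a point with density $\rho_f$, and by concavity this point is inside both polars. So the angle $\Theta_u(\rho_d)$ between $z_u$ and $z_d$ is less than $\Theta_u(\rho_f)+\Theta_d(\rho_f)$, a contradiction.

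Suppose $\rho_f<\rho_d$. Then $\theta_d<0$. Either $\theta_u\le0$, or $\theta_u=\Theta_u(\rho_f)<\Theta_u(\rho_d)$ by Lemma 1(b), since $d$ is supersonic. Again we have a contradiction. So $f=d$, and the profile is that of $\bar\chi$.

**Relative energy.** It remains to prove equality near $\xi_0$ when all states of the profile are supersonic. In case (γ) put $u=I$, $d=W$ and $n_d=\tau$.

Work in a small neighbourhood of $\xi_0$. By (A2) it splits into sets $E_U$ on which the flow is as close as we like to the profile state $U$. By (A3), $v$ has bounded variation. For $U=u,d$ we have $z_U\cdot n_U>c_U$, and the flow is exactly $U$ on $E_U\cap\{n_U\cdot x<0\}$. For $d=W$ this last set is empty.

Put $q=v-v_U$ and $\sigma=\pi(\rho)-\pi_U$, and define
$$\mathcal E_U=\rho\big(\sigma+\tfrac12|q|^2\big)-(p-p_U),\qquad J_U=\mathcal E_Uz_U+\rho\big(\sigma+\tfrac12|q|^2\big)q .$$
Up to cubic terms in $(\sigma,q)$,
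$$\mathcal E_U=\tfrac12\rho_U\big(|q|^2+\sigma^2/c_U^2\big),\qquad J_U=\mathcal E_Uz_U+\rho_U\sigma q. \tag{11}$$
So on $E_U$ we have $J_U\cdot n\ge\kappa\mathcal E_U$ whenever $z_U\cdot n-c_U$ is bounded below by a positive constant. Here and below $\kappa$ denotes a positive constant. On a wall adjacent to $E_U$, the vector $J_U$ is tangential.

For smooth $\chi$, the first equation in (1) and the symmetry of $\nabla v$ give
$$\nabla\cdot J_U+2\mathcal E_U=\big(\sigma+\tfrac12|q|^2\big)\big(\nabla\cdot(\rho z)+2\rho\big).$$
By the chain rule for BV functions [1, Theorem 3.96], the diffuse part of a derivative obeys the classical rule. So the diffuse part of $\nabla\cdot J_U$ is $-2\mathcal E_U\le0$.

Across a shock with mass flux $j$, the jump (downstream minus upstream) is
$$[J_U\cdot n]=-(z_U\cdot n)\,[j^2/\rho+p].$$
The last bracket equals $\int r\,g'(r)\,dr$ between the two densities, where $g(r)=\pi(r)+j^2/(2r^2)$. The function $g$ has equal end values and is smaller in between, so the bracket is positive. For the small shocks within $E_U$ we have $z_U\cdot n>0$. Thus $\nabla\cdot J_U\le0$ within $E_U$.

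We use the test function $\zeta_U=(\delta-n_U\cdot x-|x|^2)_+$, with $\delta>0$ small. Where $\zeta_U1_{E_U}J_U\ne0$ we have $|x|^2\le\delta$, and so $J_U\cdot\nabla\zeta_U\le-\kappa\mathcal E_U$.

**Upstream state.** The interface between $E_u$ and $E_d$, if there is one, consists of shocks with $E_u$ upstream and normal $n$ close to $n_0$. Since $z_u\cdot n_0>c_u$, we have $J_u\cdot n\ge0$ there. Hence $\nabla\cdot(1_{E_u}J_u)\le0$. Testing with $\zeta_u$ gives $\mathcal E_u=0$, so the flow is exactly $u$ on $E_u$ near $\xi_0$. This completes the proof if the profile has no shock.

**Downstream state.** Now $\chi_u-\chi$ vanishes on $E_u$, and on $E_d$ its gradient is close to $v_u-v_d$. So the interface is a Lipschitz curve $\mathcal S$ through $\xi_0$, with tangent close to $t_0$. Testing with $\zeta_d$ gives
$$\kappa\int_{E_d\cap\{\zeta_d>0\}}\mathcal E_d\le\int_{\mathcal S}\zeta_d\,J_d\cdot n. \tag{12}$$

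Let $w=\chi-\chi_d$ and $c=c_d$, and let $h,k$ belong to the shock $u\to d$. On $\mathcal S$ we have $|v-v_u|=V_u(\rho)$ and $\sigma=-w-z_d\cdot q-\frac12|q|^2$. To first order these relations read
$$q\cdot n_0=-\lambda\sigma,\qquad z^t\,q\cdot t_0=-(1-k\lambda)\sigma-w,\qquad \lambda=\frac{dV_u}{d\pi}=\frac{c^2+hk}{c^2(h+k)} .$$
Insert this in (11). For $w=0$, the quadratic part of $J_d\cdot n_0/\rho_d$ is $\sigma^2$ times
$$\frac k2\Big(\lambda^2+\frac{(1-k\lambda)^2}{(z^t)^2}+\frac1{c^2}\Big)-\lambda\ \le\ -\frac{(c^2-k^2)(k+2h)}{2c^2(h+k)^2}<0 .$$
Here we used $(z^t)^2>c^2-k^2$, which says that $d$ is supersonic. Consequently $J_d\cdot n\le-\kappa|q|^2+Cw^2$ on $\mathcal S$.

Let $y$ be arc length on $\mathcal S$ from $\xi_0$, in the direction $t_0$. Any part with $y<0$ lies in $\{n_d\cdot x<0\}$ and contributes nothing. For $y>0$ we have $|w(y)|\le\int_0^y|q|$. Since $t_0\cdot n_d>0$, the function $\zeta_d$ is nonincreasing in $y$ and vanishes for $y\ge C\delta$. Therefore
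$$\int_{\mathcal S}\zeta_dw^2\le C\delta^2\int_{\mathcal S}\zeta_d|q|^2 .$$
For small $\delta$ the right side of (12) is at most $0$. So the flow is exactly $d$ on $E_d$ near $\xi_0$, and $\mathcal S$ lies on the line $\chi_u=\chi_d$. ∎

**Remark 6.** Suppose that in case (γ) the point $P$ is critical, $a$ is the critical-type state, and (7) holds. Then (9) and the argument up to (10) are unchanged. The entry ray already has $G=z_a\cdot e_r>0$, so there is a single outgoing wave. It must be the critical-type shock.

## 4 Non-existence of other reflections

We now prove Theorem 3. From here on, $W$ and $S$ are the states at $P$.

### 4.1 Outer flow

In the wedge problem, $H$ is already defined. In the ramp problem, let $H$ be the weak-type state at $O$ if $O$ is subcritical. In both cases $v_H$ lies on the segment $(O,o]$.

The line through $v_I$ and $v_H$ bounds two closed half-planes. Call the one containing $P$ (and $o$) $\Pi_P$, and the other one $\Pi_H$. If there is no state $H$, let $\Pi_P=\mathbb R^2$ and omit all terms involving $H$. Write $\overline\Omega=\Pi_A\cap\Pi_B$, with half-planes bounded by the lines of the two walls. Define
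$$\bar\chi=\min(\chi_I,\chi_H)\ \text{ in }\Pi_H,\qquad \bar\chi=\min(\chi_0,\chi_I)\ \text{ elsewhere}.$$
On $\overline\Omega$ this function is lower semicontinuous. Let
$$Q=\overline\Omega\cap\Pi_H\cap\{\chi_H\le\chi_I\}.$$
Then $\bar\chi$ is continuous except on the segment $Q\cap\Pi_P$.

Let $K$ be the closure of $\{\chi\ne\bar\chi\}$. It is compact. Since $I$ is not parallel to $A$, the set $K$ contains the segment $L\subset A$ joining $P$ to $v_H$ (to $O$, if there is no $H$).

### 4.2 Subsolution

The state $S$ has larger density and larger $|\rho z|$ at $P$ than state $0$, by Section 2.2. The two pseudo-velocities have the same direction. So by (3), $S$ is inside the polar of $0$.

If $P$ is critical, put $\rho_1=\rho_S$. Otherwise choose $\rho_1\in(\rho_W,\rho_S)$ close to $\rho_S$. Let $a_1$ be the state with density $\rho_1$ on the ray at $P$ from Section 2.4. By Lemma 2 and continuity we may assume that:

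- $\rho_1>\rho_H$;
- inequality (4) holds for all $\rho\ge\rho_1$;
- $a_1$ is inside the polar of $0$ at $P$.

For $\rho\ge\rho_1$, let $D_U$ be the closed disc with center $v_U$ and radius $V_U(\rho)$. Define
$$C_\rho=\overline\Omega\cap D_I\cap D_0\cap(\Pi_P\cup D_H),\qquad \beta_\rho(\xi)=-\pi(\rho)-\tfrac12\operatorname{dist}(\xi,C_\rho)^2 .$$
Thus $\beta_\rho$ is the maximum of $\chi_a$ over all states with density $\rho$ and velocity in $C_\rho$.

By (2), $V_0(\rho)^2>V_0(\rho_I)^2+V_I(\rho)^2$. If $v$ lies in the closed second quadrant, then $(v-v_I)\cdot(v_I-v_0)\le0$. Hence
$$D_I\cap\{\xi_1\le0\le\xi_2\}\subset D_0. \tag{13}$$
In particular $o,v_H\in C_\rho$.

The set $C_\rho$ is the union of two pieces. Each is convex jointly in $v$ and $\pi(\rho)$, because the $V_U$ are concave. So the distance to each piece is convex in $(\xi,\pi)$, and $\beta_\rho(\xi)$ is jointly continuous.

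The next lemma says that the barrier is subsonic wherever it matters.

**Lemma 7.** *Let $\rho\ge\rho_1$ and $\xi\in\overline\Omega$. Suppose that $\xi\in\Pi_P$ and $\beta_\rho\le\min(\chi_0,\chi_I)$ at $\xi$, or that $\xi\in\Pi_H$ and $\beta_\rho\le\min(\chi_I,\chi_H)$ at $\xi$. Then $\operatorname{dist}(\xi,C_\rho)<c(\rho)$.*

*Proof.* Write $c=c(\rho)$, and let $N$ be the open disc of radius $c$ around $\xi$. Put $R_U^2=c^2+2(\pi(\rho)-\pi_U)$ and
$$\Lambda_U=\{\chi_U\ge-\pi(\rho)-c^2/2\}.$$
This is the disc with center $v_U$ and radius $R_U$.

*One state.* Since $R_U^2-c^2=h^2-k^2$ and $c>k$, we have $R_U-c<V_U(\rho)$. So if $\xi\in\Lambda_U$, the segment $[\xi,v_U]$ meets $N\cap D_U$.

*Two states.* Let $u\to d$ be a shock with $\rho_d<\rho$, and let $\xi\in\Lambda_u\cap\Lambda_d$. We claim that $[\xi,v_d]$ meets $N\cap D_u\cap D_d$.

If $r=|\xi-v_d|<c$, take the point $v_d$. Otherwise let $v=v_d+(1-c/r)(\xi-v_d)$, which is interior to $D_d$. Put $V=|v_d-v_u|$ and $Y=R_u^2-V^2$. Then $Y=R_d^2+2Vk$, where $k$ belongs to the shock $u\to d$. From $|\xi-v_u|\le R_u$ we get
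$$|v-v_u|^2-V^2\le(1-c/r)(Y-cr).$$
The right side increases on $c\le r\le R_d$. At $r=R_d$ the bound is attained, when $\xi$ lies on the shock line. At that point $d$ is supersonic, and $(\rho,v)$ is the sonic state in the direction of $z_d$. By Lemma 1(b) it is inside the polar of $u$.

So for every $\xi\in\Lambda_u\cap\Lambda_d$ with $r\ge c$, the point $v$ is interior to $D_u$ as well. Moving it slightly towards $\xi$ proves the claim.

*One state and the wall.* Let $\xi\in\Lambda_I\cap\Pi_A$. We claim that $N$ meets $D_I\cap\Pi_A$.

Let $v$ be the point of $D_I\cap\Pi_A$ nearest to $\xi$. If $v=\xi$, or if $v$ lies on the open arc, the one-state case applies. Otherwise, by symmetry, $v=(\alpha,0)$, and $\xi-v$ lies in the cone spanned by $(1,0)$ and $(\alpha,b)$. With $r=|\xi-v|$ this gives
$$R_I^2\ge|\xi-v_I|^2\ge r^2+V_I(\rho)^2+2r\alpha .$$
By (4), $r<c$.

*Points of the discs.* If $\xi\in\overline\Omega\cap\Pi_H\cap\Lambda_I\cap\Lambda_H$, the two-state case gives a point of $N\cap D_I\cap D_H$ on $[\xi,v_H]$. By (13) it belongs to $C_\rho$.

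If $\xi\in\overline\Omega\cap\Pi_P\cap\Lambda_I\cap\Lambda_0$, consider the convex sets
$$N,\ \Pi_A,\ \Pi_B,\ \Pi_P,\ D_I,\ D_0 .$$
Any three of them have a common point:

- All but $N$ contain $o$.
- All but $\Pi_A$ contain a point of $[\xi,v_I]$. This is the two-state case (the one-state case for the wedge), since $v_I\in\Pi_B\cap\Pi_P$.
- $N\cap\Pi_A$ meets $\Pi_B$ and $\Pi_P$ in $\xi$. It meets $D_I$ by the wall case, and it meets $D_0$ on $[\xi,v_0]$.

By Helly's theorem all six sets intersect, so $N$ meets $C_\rho$.

*Other points.* Let $\mu$ be the minimum of two states that appears in the hypothesis. The function $\beta_\rho-\mu$ is convex, so the points satisfying the hypothesis form a convex set. This set contains a point where $\mu>-\pi(\rho)$, namely $o$ or $v_H$.

Suppose it also contained a point with $\mu<-\pi(\rho)-c^2/2$. Then it would contain one with $\mu=-\pi(\rho)-c^2/2$. At that point the previous step gives $\beta_\rho>\mu$, a contradiction. So all points of the set lie in the discs already treated. ∎

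**Lemma 8.** *Let $a$ have density $\rho\ge\rho_1$ and $v_a\in D_I$. Let $\xi\in Q$. If $v_a\in\Pi_P$ or $\xi\in\Pi_P$, then $\chi_a(\xi)<\chi_H(\xi)$.*

*Proof.* Let $V=|v_H-v_I|$. Let $y$ and $y_a$ be the components of $\xi-v_I$ and $v_a-v_I$ in the direction of $v_H-v_I$. On $Q$ we have $V\le y\le h_H$, where $h_H$ belongs to the shock $I\to H$. The transversal components of $\xi-v_I$ and $v_a-v_I$ have nonpositive product, so
$$\chi_a-\chi_H\le\tfrac12(y-V)^2-\tfrac12(y-y_a)^2-(\pi(\rho)-\pi_H).$$
This is negative if $y_a\le V$. Otherwise it increases in $y$, and so it is at most
$$y_ah_H-\tfrac12y_a^2-(\pi(\rho)-\pi_I).$$
Let $h$ belong to the shock from $I$ with density $\rho$. Then $h>h_H$ and $y_a\le V_I(\rho)<h$. So the last expression is less than $V_Ih-\frac12V_I^2-(\pi(\rho)-\pi_I)=0$. ∎

### 4.3 First contact

For $\varepsilon>0$, say that a level $\rho\ge\rho_1$ is *reached* if $\min(\chi,\bar\chi)\le\beta_\rho-\varepsilon$ somewhere in $K$. Since $\beta_\rho\le-\pi(\rho)\to-\infty$, such levels are bounded, uniformly in $\varepsilon$.

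Assume that some level is reached for some $\varepsilon$, and hence for all smaller $\varepsilon$. Let $\rho$ be the largest level reached. By continuity,
$$\min(\chi,\bar\chi)\ge\beta_\rho-\varepsilon\quad\text{on }K,$$
with equality somewhere.

If $\varepsilon$ is small, then $\operatorname{dist}(\xi,C_\rho)<c(\rho)$ at every point of equality. Otherwise a convergent sequence of such points and levels, with $\varepsilon\to0$, would contradict Lemma 7. Fix such an $\varepsilon$.

Choose a point of equality, and let $v_a\in C_\rho$ be nearest to it. Define the density of $a$ by $\pi(\rho_a)=\pi(\rho)+\varepsilon$. Then $\min(\chi,\bar\chi)\ge\chi_a$ on $K$, so (7) holds in all of $\overline\Omega$. The contact set
$$T=\{\xi\in K:\min(\chi,\bar\chi)=\chi_a\}$$
is compact and nonempty. At each of its points, $v_a$ is a nearest point of $C_\rho$, so $a$ is subsonic there.

**Interior.** Suppose $\bar\chi>\chi_a$ at every point of $T$. Then Lemma 4 shows that $T$ is open in $\overline\Omega$. This is impossible, since $\overline\Omega$ is connected and unbounded. So there is a point $\xi_0\in T$ with $\bar\chi(\xi_0)=\chi_a(\xi_0)$.

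By Lemma 8, $\xi_0$ is not on the segment $Q\cap\Pi_P$. So near $\xi_0$, the function $\bar\chi$ is the minimum of the states $U$ that realize it at $\xi_0$. For each of these states, $v_a\in D_U$. For $I$ and $0$ this holds by the definition of $C_\rho$, and for $H$ it follows from Lemma 8. Since $\rho_a>\rho$, the state $a$ is inside all of their polars at $\xi_0$.

**Away from the walls.** If $\xi_0\in\Omega$, Proposition 5(α) gives $\chi=\bar\chi$ near $\xi_0$. This contradicts $\xi_0\in K$.

**At the walls.** If $\xi_0$ lies on a wall and is neither $O$ nor a point of $L$, then Proposition 5(β) gives the same contradiction.

Suppose $\xi_0$ is interior to $L$. The affine function $\chi_I-\chi_a$ is nonnegative on $L$ and vanishes at $\xi_0$, so $v_I-v_a$ is vertical. Since $v_a\in\Pi_A$, this gives $z_a\cdot(z_I-z_a)\le0$, contrary to Lemma 1(a).

**At the foot of the ramp.** Suppose $\xi_0=O\ne P$. By Proposition 5(γ), $O$ is subcritical, so $\bar\chi=\min(\chi_I,\chi_H)$ near $O$. By Lemma 1(a), $H$ is supersonic there. The proposition then gives $\chi=\bar\chi$ near $O$, again contradicting $\xi_0\in K$.

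**Reflection point.** Hence $\xi_0=P$. Proposition 5(γ) shows that $P$ is subcritical, and it gives statements 2 and 3 of the theorem. The inequality (9) holds on the entire quadrant, because $\chi_I-\chi_a$ is affine. It also holds with $W$ in place of $a$. Together with (7), this gives statement 1.

It remains to examine the assumption that some level is reached.

Suppose $P$ is subcritical. Then $v_{a_1}$ lies on $A$, strictly between $o$ and $P$, and is interior to $D_I\cap D_0$ for $\rho=\rho_1$. So $C_{\rho_1}$ contains points closer to $P$, and
$$\beta_{\rho_1}(P)>\chi_{a_1}(P)=\bar\chi(P).$$
Since $P\in K$, the level $\rho_1$ is reached for small $\varepsilon$.

Suppose $P$ is critical. Then the argument above shows that no level is reached for any $\varepsilon$. So $\min(\chi,\bar\chi)\ge\beta_{\rho_1}\ge\chi_{a_1}$ on $K$, where $a_1$ is the critical-type state. Remark 6 gives statements 1 and 2. Statement 3 is void by Lemma 2(a). This proves Theorem 3. ∎

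## 5 Conclusion

For the ramp and the wedge, an admissible self-similar solution has a regular reflection, or an attached shock, exactly when the shock polar allows one. The shock is never strong-type. So the detachment criterion and the selection of the weak-type shock hold for every solution in the class, and not only for the solutions that have been constructed.

Some restriction on the geometry is necessary, since for other wall arrangements trivial strong-type reflections exist [12]. We have treated only the two classical problems, and we have not used or extended the existence theory.

We have also not proved that the solution is unique away from the reflection point. Our barriers bound it from below only. Full uniqueness remains open, as do the cases of weak solutions without (A2) and (A3), and of Euler flow with vorticity.
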